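\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\supp}{supp}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iP}{\mathcal{P}}
\newcommand{\iT}{\mathcal{T}}
\newcommand{\iJ}{\mathcal{J}}
\newcommand{\iB}{\mathcal{B}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Packing dimension of exceptional sets]{Packing dimension of exceptional sets of orthogonal projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

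\begin{abstract}
Let $K\subset\R^n$ be an analytic set of Hausdorff dimension $\gamma$ and let $\sigma<\gamma$. Let $E$ be the set of $m$-planes onto which $K$ projects to a set of packing dimension at most $\sigma$. We prove that the packing dimension of $E$ is at most $m(n-m-1)+\sigma$. This is the bound that Kaufman and Mattila obtained for the Hausdorff dimension of $E$.

In the plane we improve the bound to $(2\sigma-\gamma)/(1+\sigma-\gamma)$ for $\gamma/2\leq\sigma<\min\{1,\gamma\}$. This tends to zero as $\sigma$ decreases to $\gamma/2$, which proves a conjecture of Orponen. Examples show that the planar bound is optimal up to a factor depending only on $\gamma$, and that it is asymptotically sharp as $\sigma$ increases to $\min\{1,\gamma\}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Main Theorem}
We write $\dim A$ for the Hausdorff dimension and $\Dim A$ for the packing dimension of a set $A$. Let $1\leq m<n$ be integers, let $G(n,m)$ be the Grassmannian of $m$-dimensional linear subspaces of $\R^n$, and let $P_V$ be the orthogonal projection onto $V\in G(n,m)$.

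\begin{definition}
For $K\subset\R^n$ and $\sigma\geq0$ the \emph{exceptional set} of $K$ at level $\sigma$ is
\[E_m(K,\sigma)=\{V\in G(n,m): \Dim P_V(K)\leq\sigma\}.\]
\end{definition}

Classical projection theorems bound the Hausdorff dimension of this set. We bound its packing dimension.

\begin{mt}
Let $K\subset\R^n$ be an analytic set and let $\gamma=\dim K$.
\begin{enumerate}[(1)]
\item If $0\leq\sigma<\gamma$, then
\[\Dim E_m(K,\sigma)\leq m(n-m-1)+\sigma.\]
\item If $n=2$ and $\gamma/2\leq\sigma<\min\{1,\gamma\}$, then
\[\Dim E_1(K,\sigma)\leq\frac{2\sigma-\gamma}{1+\sigma-\gamma}.\]
\end{enumerate}
\end{mt}

Orponen \cite[Section~1]{O} conjectured that $\Dim E_1(K,\sigma)\to0$ as $\sigma$ decreases to $(\dim K)/2$ for planar sets $K$. Part (2) confirms this with a linear rate.

\begin{corollary}\label{c:O}
Let $K\subset\R^2$ be an analytic set with $\dim K=\gamma\in(0,2)$. If $0\leq\eps<\min\{1,\gamma\}-\gamma/2$, then
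\[\Dim E_1(K,\gamma/2+\eps)\leq\frac{4\eps}{2-\gamma}.\]
In particular, $\Dim E_1(K,\gamma/2)=0$.
\end{corollary}

Since packing dimension is countably stable, part (1) has the following consequence. By Theorem~\ref{t:ex1} below, the bound cannot be lowered for any $n$, $m$ and $\gamma$.

\begin{corollary}\label{c:K}
Let $K\subset\R^n$ be an analytic set with $\dim K=\gamma\in(0,m]$. Then
\[\Dim\{V\in G(n,m): \Dim P_V(K)<\gamma\}\leq m(n-m-1)+\gamma.\]
\end{corollary}

We do not determine the best bound for every pair $(\gamma,\sigma)$. In the plane it lies between $2\sigma-\gamma$ and the bound of the Main Theorem, and these differ by a factor of at most $2$ when $\gamma\leq1$.

\begin{problem}
For $\gamma/2<\sigma<\min\{1,\gamma\}$, find the supremum of $\Dim E_1(K,\sigma)$ over all compact sets $K\subset\R^2$ with $\dim K=\gamma$.
\end{problem}

\subsection{Related work and further results}
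We recall what is known for the two ways of measuring exceptional sets, and then state our examples. A broader account is given in \cite{F70}.

\subsubsection{Hausdorff dimension of exceptional sets}
The planar case of the next theorem is in \cite{Ka} and the general case is in \cite{Ma}. Examples showing its sharpness as $\sigma\to\dim K$ were given in \cite{KM}.

\begin{theorem}[Kaufman, Mattila]\label{t:KM}
If $K\subset\R^n$ is analytic and $0\leq\sigma<\dim K$, then
\[\dim\{V\in G(n,m): \dim P_V(K)\leq\sigma\}\leq m(n-m-1)+\sigma.\]
\end{theorem}

For planar sets with $\dim K>1$, Falconer \cite{F} and Peres and Schlag \cite{PS} obtained the bound $1+\sigma-\dim K$. Bourgain \cite{Bo} showed that the Hausdorff dimension of the exceptional set tends to zero as $\sigma$ decreases to $(\dim K)/2$. The optimal estimate was conjectured by Oberlin \cite{Ob} and proved by Ren and Wang \cite{RW}, building on work of Orponen and Shmerkin \cite{OS}.

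\begin{theorem}[Ren--Wang]\label{t:Ob}
If $K\subset\R^2$ is Borel and $0\leq\sigma\leq\min\{1,\dim K\}$, then
\[\dim\{V\in G(2,1): \dim P_V(K)<\sigma\}\leq\max\{2\sigma-\dim K,0\}.\]
\end{theorem}

Falconer and Howroyd \cite{FH} estimated the Hausdorff dimension of $E_m(K,\sigma)$ by means of packing dimension profiles.

\subsubsection{Packing dimension of exceptional sets}
The estimates above give no information on the packing dimension of exceptional sets. Rams \cite{Ra} obtained the bound of Theorem~\ref{t:KM} for the packing dimension of the exceptional parameters in transversal self-conformal families. Orponen \cite{O} and Bushling \cite{Bu} obtained it for projections of self-similar or homogeneous sets and related classes. Wu \cite{Wu} showed that planar measures with a uniform entropy dimension have only countably many exceptional directions for the packing dimension of their projections.

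For general sets, Orponen \cite[Theorems~1.5 and~1.7]{O} found two obstructions. There is a compact planar set of positive length whose projections have Hausdorff dimension zero in a set of directions of packing dimension one. There are also compact planar sets $K$ of any given packing dimension with $\Dim E_1(K,(\Dim K)/2)=1$. Thus the Main Theorem fails if $\Dim P_V(K)$ is replaced by $\dim P_V(K)$, and also if $\dim K$ is replaced by $\Dim K$. In the remaining case, the best general estimate known to us is \cite[Theorem~1.12]{O}.

\begin{theorem}[Orponen]\label{t:O}
Let $K\subset\R^2$ be analytic with $\dim K=\gamma\in(0,1]$, and let $\gamma/2\leq\sigma<\gamma$. Then
\[\Dim E_1(K,\sigma)\leq\min\left\{\frac{\sigma\gamma}{\gamma+\sigma(\gamma-1)},\ \sigma+\frac{2(2\sigma-\gamma)(1-\gamma)}{\gamma}\right\}.\]
\end{theorem}

This bound is never smaller than $\sigma$, and it equals $\sigma$ if $\gamma=1$. It equals $\gamma/2$ at $\sigma=\gamma/2$, and it tends to $1$ as $\sigma\to\gamma$. Our planar bound is strictly smaller than $\sigma$, and the two corresponding values are $0$ and $\gamma$.

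The following two theorems limit further improvements.

\begin{theorem}\label{t:ex1}
Let $\frac{m}{m+1}\gamma\leq\sigma<\min\{m,\gamma\}$. There is a compact set $K\subset\R^n$ with $\dim K=\gamma$ and
\[\Dim E_m(K,\sigma)\geq m(n-m-1)+\sigma-m(\gamma-\sigma).\]
For $n=2$ the right-hand side is $2\sigma-\gamma$.
\end{theorem}

\begin{theorem}\label{t:ex2}
For each $\gamma\in[1,2)$ there is a constant $C>1$ with the following property. For every $\sigma\in(1-1/C,1)$ there is a compact set $K\subset\R^2$ with $\dim K=\gamma$ and
\[\Dim E_1(K,\sigma)\geq1-C(1-\sigma).\]
\end{theorem}

Theorem~\ref{t:ex1} shows that the linear rate in Corollary~\ref{c:O} is the right one. A qualitative form of Theorem~\ref{t:ex2} for $\gamma=1$ is due to Orponen \cite{O}. For $\gamma>1$, Theorem~\ref{t:ex2} shows that the bounds $1+\sigma-\gamma$ and $2\sigma-\gamma$ are both false for $\Dim E_1(K,\sigma)$.

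\subsection{Overview}
A set of directions of large packing dimension may be large only along a sparse sequence of scales. At such a scale it may lie in a very short arc. The projections in the directions of a short arc differ only in how they act on long thin rectangles, so we need to control a measure on rectangles of all eccentricities at once.

Our starting point is the method that Balka \cite[Section~4]{Ba} used for Gaussian random fields, extending a lemma of Falconer and Mattila \cite{FM}. At almost every point of an \emph{arbitrary} measure, the mass of a rectangle grows essentially no faster than its volume when the sides are enlarged independently. This allows one to treat the coordinates separately and to combine the result with a first moment estimate. We apply this idea to rectangles aligned with the fibres of the projection. The proof has three further ingredients.
\begin{enumerate}[(1)]
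\item At almost every point, the logarithms of the masses of these rectangles are also essentially submodular. They give rise to a Lipschitz function $\Phi$ of two variables, see Theorem~\ref{t:prof}.
\item Submodularity lets us use one good scale of the direction set repeatedly, at finer and finer scales of $K$. This gives part (1) of the Main Theorem.
\item In the plane, the discretized theorem of Ren and Wang makes $\Phi$ behave like the counting function of a sumset. An argument modelled on Schnirelmann's inequality for the density of a sumset \cite[Chapter~7]{Na} then gives part (2). Indeed, with $\beta=\gamma-\sigma$ and $\tau=\Dim E_1(K,\sigma)$, part (2) reads $\sigma\geq\beta+\tau-\beta\tau$.
\end{enumerate}
Encoding the branching of a measure by a Lipschitz function is an idea of Keleti and Shmerkin \cite{KS}. Working at a single typical pair of a point and a direction parallels the algorithmic method of Lutz and Stull \cite{LS}.

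\subsection{Organization}
Section~\ref{s:pr} fixes notation, lists the results that we quote, and states Theorem~\ref{t:prof}. Section~\ref{s:main} derives the Main Theorem from it. The measure-theoretic work is in Section~\ref{s:tech}, where Theorem~\ref{t:prof} is proved. Section~\ref{s:ex} contains the constructions for Theorems~\ref{t:ex1} and~\ref{t:ex2}.

\section{Preliminaries}\label{s:pr}

Logarithms are in base $2$. For $z\in\R^d$ and $i\in\N$ let $D_i(z)$ be the half-open dyadic cube of side $2^{-i}$ containing $z$. A real function $f$ is called \emph{$s$-steep} on an interval with left endpoint $c$ if $f(w)-f(c)\geq s(w-c)$ for all $w$ in the interval.

Let $\M$ be the space of real $m\times(n-m)$ matrices, and put
\[\kappa=m(n-m-1).\]
For $x=(x_1,x_2)\in\R^m\times\R^{n-m}$ and $\theta\in\M$ let
\[\pi_\theta x=x_1-\theta x_2.\]
The map $\theta\mapsto V=(\ker\pi_\theta)^\perp$ is a smooth chart of $G(n,m)$, and the sets $\pi_\theta(K)$ and $P_V(K)$ differ by a linear isomorphism. Permuting the coordinates of $\R^n$ gives finitely many such charts, which cover $G(n,m)$.

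\subsection{Packing dimension and measures}
We use the definition of $\Dim A$ as the infimum of $\sup_i\overline{\dim}_M A_i$ over all countable covers of $A$ by bounded sets $A_i$, where $\overline{\dim}_M$ is the upper Minkowski dimension. Part (i) below is Frostman's lemma, see \cite[Appendix~B]{BP}. Part (ii) is its counterpart for packing dimension, see \cite{Cu,HT,JP}.

\begin{theorem}\label{t:Fr}
Let $A\subset\R^d$ be analytic.
\begin{enumerate}[(i)]
\item If $0<\gamma<\dim A$, then there are a constant $C$ and a Borel probability measure $\mu$ with compact support in $A$ such that $\mu(B(x,r))\leq Cr^\gamma$ for all $x$ and $r>0$.
\item If $0<\tau<\Dim A$, then there is a Borel probability measure $\nu$ with compact support in $A$ such that $\limsup_{i\to\infty}-i^{-1}\log\nu(D_i(z))\geq\tau$ for $\nu$-a.e.\ $z$.
\end{enumerate}
\end{theorem}

\subsection{The discretized Furstenberg estimate}
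Let $\delta$ be a negative integer power of $2$. A finite non-empty family $\iP$ of dyadic squares of side $\delta$ is a \emph{$(\delta,s,C)$-set} if each ball of radius $r\in[\delta,1]$ meets at most $Cr^s\#\iP$ of them. A \emph{dyadic $\delta$-tube} is the union of the lines $\{z\in\R^2:\pi_\xi z=c\}$, where $(\xi,c)$ runs over a dyadic square of side $\delta$ in $[-1,1]\times\R$. We identify a tube with this square. Put
\[\chi(s,t)=\min\{t,(s+t)/2,1\}.\]
The next statement is \cite[Theorem~4.1]{RW}, with the two coordinates interchanged. It is needed only for part (2) of the Main Theorem.

\begin{theorem}[Ren--Wang]\label{t:RW}
Let $s\in(0,1]$, $t\in(0,2]$ and $\lambda<\chi(s,t)$. There is $\zeta>0$ such that the following holds for all small enough $\delta$. Let $\iP$ be a $(\delta,t,\delta^{-\zeta})$-set of squares in $[0,1)^2$. For each $P\in\iP$ let $\iT(P)$ be a $(\delta,s,\delta^{-\zeta})$-set of exactly $M$ dyadic $\delta$-tubes meeting $P$. Then
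\[\#\bigcup_{P\in\iP}\iT(P)\geq\delta^{-\lambda}M.\]
\end{theorem}

\subsection{Profiles}\label{ss:prof}
Let $\gamma>0$. Let $\mu$ be a Borel probability measure with compact support in $[0,1)^n$ such that $\mu(B(x,r))\leq Cr^\gamma$ for all $x$ and $r>0$. Let $\nu$ be any compactly supported Borel probability measure on $\M$.

\begin{notation}
For $x\in\R^n$, $\theta\in\M$ and $i,j\in\N$ let
\[Q_{i,j}(x,\theta)=\{x'\in\R^n: \pi_\theta x'\in D_i(\pi_\theta x)\textrm{ and }x_2'\in D_j(x_2)\}.\]
For fixed $\theta,i,j$ these sets partition $\R^n$, and we call them \emph{cells}. Put
\[\phi(i,j)=-\log\mu(Q_{i,j}(x,\theta))\quad\textrm{and}\quad\psi(i)=-\log\nu(D_i(\theta)).\]
These are Borel functions of $(x,\theta)$, and they are finite $\mu\times\nu$-almost everywhere.
\end{notation}

\begin{definition}
A pair of functions $\Phi\colon[0,\infty)^2\to[0,\infty)$ and $g\colon[0,\infty)\to[0,\infty)$ is the \emph{profile} of $(x,\theta)$ along a sequence of integers $N_k\to\infty$ if, locally uniformly,
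\[\frac{\phi(\lfloor hN_k\rfloor,\lfloor vN_k\rfloor)}{N_k}\to\Phi(h,v)\quad\textrm{and}\quad\frac{\psi(\lfloor uN_k\rfloor)}{N_k}\to g(u).\]
\end{definition}

\begin{theorem}\label{t:prof}
For $\mu\times\nu$-a.e.\ $(x,\theta)$ the following holds. Every sequence of integers tending to infinity has a subsequence along which the profile of $(x,\theta)$ exists, and every profile $(\Phi,g)$ of $(x,\theta)$ has the following properties.
\begin{enumerate}
\item[(P1)] $\Phi$ and $g$ vanish at the origin, and they are non-decreasing and Lipschitz in each variable. If $n=2$, the Lipschitz constants are at most $1$.
\item[(P2)] If $v\leq w$, then $h\mapsto\Phi(h,w)-\Phi(h,v)$ is non-increasing.
\item[(P3)] $\Phi(h,h)\geq\gamma h$ for all $h\geq0$.
\item[(P4)] For all $v\geq0$ and $\eps>0$,
\[\Phi(v+1,v)\geq\min\{\Phi(v+1,v+\eps),\ \gamma v+g(1)-\kappa-m\eps\}.\]
\item[(P5)] Let $n=2$, $u,v\geq0$, $r>0$, $s\in(0,1]$ and $t\in(0,2]$. If $g$ is $s$-steep on $[u,u+r]$ and $w\mapsto\Phi(u+w,w)$ is $t$-steep on $[v,v+r]$, then
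\[\Phi(u+v+r,v)-\Phi(u+v,v)\geq r\chi(s,t).\]
\end{enumerate}
\end{theorem}

\section{The proof of the Main Theorem}\label{s:main}

Both bounds are continuous in $\gamma$. Hence it suffices to prove them with $\gamma$ an arbitrary number satisfying $\sigma<\gamma<\dim K$, and $\gamma$ has this meaning throughout the section. We first reduce the problem to one about profiles.

\begin{lemma}\label{l:red}
If $\Dim E_m(K,\sigma)>\tau>0$, then there is a pair $(\Phi,g)$ satisfying {\rm(P1)--(P5)} such that $g(1)\geq\tau$ and
\begin{equation}\label{eq:sig}
\Phi(h,0)\leq\sigma h\quad\textrm{for all }h\geq0.
\end{equation}
\end{lemma}

\begin{proof}
After permuting the coordinates we may assume that the set
\[E=\{\theta\in\M:\Dim\pi_\theta(K)\leq\sigma\}\]
satisfies $\Dim E>\tau$. Choose $\mu$ on $K$ by Theorem~\ref{t:Fr}(i). Homotheties of $K$ do not change $E$, so we may assume that $\supp\mu\subset[0,1)^n$. Then $\phi(i,0)=-\log\mu_\theta(D_i(\pi_\theta x))$ for $x\in\supp\mu$, where $\mu_\theta=\mu\circ\pi_\theta^{-1}$. By Fubini's theorem the set
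\[E'=\Big\{\theta\in\M:\limsup_{i\to\infty}\phi(i,0)/i\leq\sigma\textrm{ for $\mu$-a.e.\ }x\Big\}\]
is Borel.

We claim that $E\subset E'$. Let $\theta\in E$ and $\sigma'>\sigma$. Cover $\pi_\theta(K)$ by countably many sets $F$ with $\overline{\dim}_MF<\sigma'$. For each such $F$, the total $\mu_\theta$-mass of the dyadic cubes of side $2^{-i}$ that meet $F$ and have mass below $2^{-\sigma'i}$ is exponentially small in $i$. By the Borel--Cantelli lemma, $\limsup_i\phi(i,0)/i\leq\sigma'$ for $\mu$-a.e.\ $x$. This proves the claim.

Choose $\nu$ on $E'$ by Theorem~\ref{t:Fr}(ii). Then almost every $(x,\theta)$ satisfies the conclusion of Theorem~\ref{t:prof}, as well as $\limsup_i\phi(i,0)/i\leq\sigma$ and $\limsup_i\psi(i)/i\geq\tau$. Take a profile of such a pair along a sequence $N_k$ with $\liminf_k\psi(N_k)/N_k\geq\tau$.
\end{proof}

\subsection{The bound in all dimensions}

\begin{proof}[Proof of part {\rm(1)} of the Main Theorem]
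Suppose that the bound fails. By Lemma~\ref{l:red} there are $\eps>0$ and a pair $(\Phi,g)$ satisfying (P1)--(P4), \eqref{eq:sig}, and $g(1)-\kappa-m\eps>\sigma$. We show by induction that
\begin{equation}\label{eq:ind}
\Phi(v+1,v)=\Phi(v+1,0)\quad\textrm{for }v=0,\eps,2\eps,\dots.
\end{equation}
The case $v=0$ is trivial. If \eqref{eq:ind} holds for $v$, then
\[\Phi(v+1,v)\leq\sigma(v+1)<\gamma v+g(1)-\kappa-m\eps.\]
Hence (P4) gives $\Phi(v+1,v+\eps)\leq\Phi(v+1,v)=\Phi(v+1,0)$. By (P1) and (P2),
\[0\leq\Phi(v+\eps+1,v+\eps)-\Phi(v+\eps+1,0)\leq\Phi(v+1,v+\eps)-\Phi(v+1,0)\leq0.\]
Thus \eqref{eq:ind} holds for $v+\eps$.

Now (P3), \eqref{eq:ind} and \eqref{eq:sig} give $\gamma v\leq\Phi(v+1,v)\leq\sigma(v+1)$ for arbitrarily large $v$. This contradicts $\sigma<\gamma$.
\end{proof}

\subsection{The bound in the plane}
We begin with an analogue of Schnirelmann's inequality for Lipschitz functions. A \emph{gap} of a closed set $S\subset\R$ is a bounded component of $\R\setminus S$. We will twice use the following consequence of the fundamental theorem of calculus. Let $c<d$ be points of $S$ and let $H$ be Lipschitz on $[c,d]$. If $H'\geq0$ almost everywhere on $S\cap[c,d]$, and $H(w')\geq H(w)$ for every gap $(w,w')\subset[c,d]$, then $H(d)\geq H(c)$.

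\begin{lemma}\label{l:Sch}
Let $Y,Z,g\colon[0,\infty)\to[0,\infty)$ be non-decreasing $1$-Lipschitz functions vanishing at $0$. Let $0<b<1$, and assume that $Y(v)\geq bv$ for all $v$ and that $\tau=g(1)>0$. Assume also that
\begin{equation}\label{eq:block}
Z(u+v+r)-Z(u+v)\geq r\min\{1,p+s\}
\end{equation}
whenever $u,v\geq0$, $r,p,s>0$, $u+r\leq1$, $Y$ is $p$-steep on $[v,v+r]$, and $g$ is $s$-steep on $[u,u+r]$. Then
\[\sup_{h\geq1}\frac{Z(h)}{h}\geq b+\tau-b\tau.\]
\end{lemma}

\begin{proof}
Put $\lambda=b+\tau-b\tau$. Note that $\min\{1,p+s\}\geq p+s-ps$ for $p,s\in[0,1]$.

Suppose that $Y$ is $p$-steep on $[v,\infty)$ for some $p>0$. If $g'(u)>s>0$, then $g$ is $s$-steep on $[u,u+r]$ for small $r$. Hence \eqref{eq:block} gives
\begin{equation}\label{eq:der}
Z'(u+v)\geq p+(1-p)g'(u)\quad\textrm{for a.e.\ $u\in[0,1]$ with $g'(u)>0$}.
\end{equation}
In particular, for such $v$,
\begin{equation}\label{eq:mon}
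u\mapsto Z(u+v)-g(u)\textrm{ is non-decreasing on }[0,1].
\end{equation}

The function $\widetilde g(u)=g(u)-\tau u$ vanishes at $0$ and $1$, so it attains its minimum over $[0,1]$ at some $a\in[0,1)$. Then $g$ is $\tau$-steep on $[a,1]$. Put $\ell=1-g(a)/\tau$. Since $0\leq g(a)\leq\tau a$, we have
\[0<1-a\leq\ell\leq1\quad\textrm{and}\quad g(1)-g(a)=\tau\ell.\]

\smallskip\noindent\textbf{Step I.} We show that
\begin{equation}\label{eq:Za}
Z(a)\geq\lambda g(a)/\tau=\lambda(1-\ell).
\end{equation}
Let $S_1$ be the set of $u\in[0,a]$ with $\widetilde g(u)=\min_{[0,u]}\widetilde g$. It is closed and contains $0$ and $a$. At almost every $u\in S_1$ we have $g'(u)\leq\tau$. Thus \eqref{eq:der} with $v=0$ and $p=b$ gives $Z'(u)\geq\lambda g'(u)/\tau$; this is trivially true where $g'(u)=0$.

If $(u,u')$ is a gap of $S_1$, then $\widetilde g\geq\widetilde g(u)=\widetilde g(u')$ on $[u,u']$. So $g$ is $\tau$-steep on $[u,u']$, and \eqref{eq:block} with $v=0$ and $p=b$ gives
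\[Z(u')-Z(u)\geq\lambda(u'-u)=\lambda(g(u')-g(u))/\tau.\]
Applying the remark before the lemma to $Z-\lambda g/\tau$ proves \eqref{eq:Za}.

\smallskip\noindent\textbf{Step II.} Fix $0<\eta<b$, and put
\[\widetilde Y(v)=Y(v)-\eta v\quad\textrm{and}\quad\lambda_\eta=\tau+(1-\tau)(b-\eta)\leq\lambda.\]
Let $S_2$ be the set of $v\geq0$ such that $Y$ is $\eta$-steep on $[v,\infty)$, that is, $\widetilde Y(v)=\min_{[v,\infty)}\widetilde Y$. Since $\widetilde Y(v)\geq(b-\eta)v$, the set $S_2$ is closed, unbounded, and contains $0$. Moreover, $\widetilde Y$ takes equal values at the two ends of each gap of $S_2$. Define
\[H(v)=Z(a+v)-\tau v-(1-\tau)\widetilde Y(v).\]
We claim that
\begin{equation}\label{eq:H}
H(v)\geq Z(a)\quad\textrm{if $v\in S_2$ and all gaps of $S_2$ in $[0,v]$ have length at most $\ell$}.
\end{equation}
At almost every $v\in S_2$ we have $Y'(v)\geq\eta>0$. Applying \eqref{eq:block} with $u=a$, $s=\tau$, $p<Y'(v)$ and small $r$, we get $Z'(a+v)\geq\tau+(1-\tau)Y'(v)$. Hence $H'\geq0$ almost everywhere on $S_2$.

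Next let $v\in S_2$ and $0\leq w\leq\ell$, and put $a_w=\min\{a+w,1\}$. Then \eqref{eq:mon} gives
\begin{equation}\label{eq:fill}
Z(a_w+v)-Z(a+v)\geq g(a_w)-g(a)\geq\tau w.
\end{equation}
The last inequality follows from steepness if $a+w\leq1$, and from $g(1)-g(a)=\tau\ell$ otherwise. As $Z$ is non-decreasing, \eqref{eq:fill} shows that $H(v+w)\geq H(v)$ for each gap $(v,v+w)$ with $w\leq\ell$. Since $H(0)=Z(a)$, this proves \eqref{eq:H}.

\smallskip\noindent\textbf{Step III.} If no gap of $S_2$ is longer than $\ell$, then \eqref{eq:H} gives $Z(a+v)\geq\lambda_\eta v$ for arbitrarily large $v$. Hence $\sup_{h\geq1}Z(h)/h\geq\lambda_\eta$.

Otherwise let $(v,v')$ be the first gap longer than $\ell$. Then
\[\widetilde Y(v)=\widetilde Y(v')\geq(b-\eta)(v+\ell).\]
By \eqref{eq:fill} with $w=\ell$, followed by \eqref{eq:H} and \eqref{eq:Za}, we obtain
\begin{align*}
Z(1+v)&\geq Z(a+v)+\tau\ell\\
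&\geq Z(a)+\tau(v+\ell)+(1-\tau)\widetilde Y(v)\\
&\geq\lambda(1-\ell)+\lambda_\eta(v+\ell)\geq\lambda_\eta(1+v).
\end{align*}
So $\sup_{h\geq1}Z(h)/h\geq\lambda_\eta$ in this case too. Letting $\eta\to0$ finishes the argument.
\end{proof}

The next lemma extracts functions $Y$ and $Z$ as above from a planar profile.

\begin{lemma}\label{l:YZ}
Let $n=2$, and let $(\Phi,g)$ satisfy {\rm(P1)--(P5)} and \eqref{eq:sig}. Let $0<b<\gamma-\sigma$. Then there are non-decreasing $1$-Lipschitz functions $Y,Z$ vanishing at $0$ such that $Y(v)\geq bv$ for all $v\geq0$, $Z(h)\leq\sigma h$ for all $h\geq1$, and \eqref{eq:block} holds under the conditions stated in Lemma~\ref{l:Sch}.
\end{lemma}

\begin{proof}
For $v\leq w$ define
\[y[v,w]=\inf\sum_{l=0}^{L-1}\big(\Phi(v_l+1,v_{l+1})-\Phi(v_l+1,v_l)\big),\]
where the infimum is over all partitions $v=v_0\leq\dots\leq v_L=w$. By (P2), refining a partition does not increase the sum. Hence $y[v,w]=y(w)-y(v)$, where $y(v)=y[0,v]$. Using (P2) once more, we get
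\begin{equation}\label{eq:y}
\Phi(w+1,w)-\Phi(w+1,v)\leq y(w)-y(v)\leq\Phi(v+1,w)-\Phi(v+1,v).
\end{equation}
In particular, $y$ is non-decreasing and $1$-Lipschitz.

By \eqref{eq:y}, (P3) and \eqref{eq:sig} we have $y(w)\geq\gamma w-\sigma(w+1)$. Therefore $y(w)-bw$ attains its minimum over $[0,\infty)$ at some point $c$, and $y(c)\leq bc$. Define
\[Y(v)=y(c+v)-y(c)\quad\textrm{and}\quad Z(h)=\Phi(c+h,c)-\Phi(c,c).\]
Then $Y(v)\geq bv$ by the choice of $c$. If $h\geq1$, then (P2) and \eqref{eq:y} give
\[\Phi(c+h,c)-\Phi(c+h,0)\leq\Phi(c+1,c)-\Phi(c+1,0)\leq y(c)\leq bc.\]
Consequently $Z(h)\leq\sigma(c+h)+bc-\gamma c\leq\sigma h$.

It remains to check \eqref{eq:block}. Let $u,v,r,p,s$ be as in Lemma~\ref{l:Sch}, and put $v'=c+v$. For $0<w\leq r$ let
\begin{align*}
F(w)&=\Phi(u+v'+w,v'+w)-\Phi(u+v',v'),\\
G(w)&=\Phi(u+v'+w,v')-\Phi(u+v',v').
\end{align*}
Since $u+w\leq1$, (P2) and \eqref{eq:y} give
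\[F(w)-G(w)\geq\Phi(v'+1,v'+w)-\Phi(v'+1,v')\geq Y(v+w)-Y(v)\geq pw.\]
Let $t=\inf_{0<w\leq r}F(w)/w$. Then $0<p\leq t\leq2$, and also $s\leq1$. By (P5) on intervals of length $w$, we have $G(w)\geq w\chi$ for all $0<w\leq r$, where $\chi=\chi(s,t)$. Thus $F(w)\geq(p+\chi)w$ for all such $w$, so
\[t\geq p+\chi.\]
In particular $\chi\neq t$. Hence either $\chi=1$, or $2\chi=s+t\geq s+p+\chi$. In both cases $\chi\geq\min\{1,p+s\}$. Finally, $c\leq v'$ and (P2) give
\[Z(u+v+r)-Z(u+v)\geq G(r)\geq r\min\{1,p+s\}.\qedhere\]
\end{proof}

\begin{proof}[Proof of part {\rm(2)} of the Main Theorem]
Put $\beta=\gamma-\sigma$. As $\gamma<\dim K\leq2\sigma$, we have $0<\beta<\sigma<1$. Suppose that $\Dim E_1(K,\sigma)>\tau>0$, and take $(\Phi,g)$ from Lemma~\ref{l:red}. For every $0<b<\beta$, Lemmas~\ref{l:YZ} and~\ref{l:Sch} give
\[\sigma\geq b+(1-b)g(1)\geq b+(1-b)\tau.\]
Letting $b\to\beta$, we conclude that
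\[\tau\leq\frac{\sigma-\beta}{1-\beta}=\frac{2\sigma-\gamma}{1+\sigma-\gamma}.\qedhere\]
\end{proof}

\section{The proof of Theorem~\ref{t:prof}}\label{s:tech}

Let $\mu$ and $\nu$ be as in Subsection~\ref{ss:prof}. The constants implicit in $\lesssim$ may depend on $n$, $\mu$ and $\nu$. We usually omit $(x,\theta)$ from $Q_{i,j}(x,\theta)$.

\subsection{Masses of rectangles at typical points}
The first lemma is the form of the growth estimate of \cite{Ba,FM} that suits partitions. It holds for every Borel probability measure, so it applies to $\nu$ as well.

\begin{lemma}\label{l:gr}
Let $\iP$ be a countable Borel partition of $\R^n$, and let $P(x)$ be the element containing $x$. To each $P\in\iP$ assign a Borel set $P^*$, so that each point lies in $P^*$ for at most $L$ elements $P\in\iP$. Then
\[\int\frac{\mu(P(x)^*)}{\mu(P(x))}\dd\mu(x)\leq L.\]
\end{lemma}

\begin{proof}
The integral is at most $\sum_{P\in\iP}\mu(P^*)\leq L$.
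\end{proof}

If $n=2$ and $a,j\in\N$, let $\theta_a$ be the left endpoint of $D_a(\theta)$ and put
\[\widehat Q_{a,j}=\widehat Q_{a,j}(x,\theta)=Q_{a+j,j}(x,\theta_a).\]

\begin{lemma}\label{l:typ}
For $\mu\times\nu$-a.e.\ $(x,\theta)$ the following hold for all large $M$ and all non-negative integers $i\leq i'$, $j\leq j'$, $N$, $a$ smaller than $M$.
\begin{enumerate}[(a)]
\item We have
\begin{align*}
0\leq\phi(i',j')-\phi(i,j)&\leq m(i'-i)+(n-m)(j'-j)+6\log M,\\
0\leq\psi(i')-\psi(i)&\leq m(n-m)(i'-i)+6\log M.
\end{align*}
\item $\phi(i',j')+\phi(i,j)\leq\phi(i',j)+\phi(i,j')+6\log M$.
\item We have
\[\phi(j+N,j)\geq\min\{\phi(j+N,j'),\ \gamma j+\psi(N)-\kappa N-m(j'-j)\}-7\log M.\]
\item If $n=2$, then $|\phi(a+j,j)+\log\mu(\widehat Q_{a,j})|\leq6\log M$. If in addition $i\geq a+j$, then
\[\mu(Q_{i,j})\leq M^6\mu(Q_{i,j}\cap\widehat Q_{a,j}).\]
\end{enumerate}
\end{lemma}

\begin{proof}
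Consider a family of non-negative Borel functions of $(x,\theta)$, indexed by at most four non-negative integers, whose $\mu\times\nu$-integrals are uniformly bounded. By Markov's inequality, the set where some function with all indices below $M$ exceeds $M^6$ has measure $O(M^{-2})$. By the Borel--Cantelli lemma, almost every $(x,\theta)$ lies outside this set for all large $M$. So it suffices to bound the integrals of suitable ratios.

(a) The lower bounds hold because the partitions are nested. For fixed $\theta$, apply Lemma~\ref{l:gr} to the cells $Q_{i',j'}$, where $P^*$ is the cell $Q_{i,j}$ containing $P$ and $L=2^{m(i'-i)+(n-m)(j'-j)}$. The estimate for $\psi$ follows in the same way.

(b) Fix $\theta$. Inside a cell $Q=Q_{i,j}$, the cells $Q_{i',j'}$ are in bijection with the pairs consisting of a cell $Q_{i',j}\subset Q$ and a cell $Q_{i,j'}\subset Q$. Hence
\[\int\frac{\mu(Q_{i',j})\,\mu(Q_{i,j'})}{\mu(Q_{i',j'})\,\mu(Q_{i,j})}\dd\mu(x)\leq\sum_{Q:\,\mu(Q)>0}\frac{\mu(Q)^2}{\mu(Q)}=1.\]

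(c) Let $Q'$ be the set of $x'\in Q_{j+N,j}$ with $|x_2'-x_2|<2^{-j'}$, and let $Q''=Q_{j+N,j}\setminus Q'$. The set $Q'$ lies in the union of the $3^{n-m}$ cells obtained from $Q_{j+N,j'}$ by replacing $D_{j'}(x_2)$ with an equal or adjacent cube. By Lemma~\ref{l:gr}, for each $\theta$,
\begin{equation}\label{eq:Q1}
\int\frac{\mu(Q')}{\mu(Q_{j+N,j'})}\dd\mu(x)\leq3^{n-m}.
\end{equation}
If $\theta\in\supp\nu$ and $x'\in Q''$, then
\[|x'-x|\lesssim2^{-j},\qquad|x_2'-x_2|\geq2^{-j'},\qquad|\pi_\theta(x'-x)|\lesssim2^{-j-N}.\]
Fix $x$ and $x'$. The last two conditions confine $\theta$ to a neighbourhood of radius $\lesssim2^{j'-j-N}$ of an affine subspace of $\M$ of codimension $m$. As $\supp\nu$ is bounded, these $\theta$ lie in $\lesssim2^{\kappa N+m(j'-j)}$ dyadic cubes of side $2^{-N}$. The integral of $1/\nu(D_N(\theta))$ over each such cube is at most $1$. By Fubini's theorem and the Frostman condition on $\mu$, for each $x$ we get
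\begin{equation}\label{eq:Q2}
\int\frac{\mu(Q'')}{\nu(D_N(\theta))}\dd\nu(\theta)\lesssim2^{-\gamma j+\kappa N+m(j'-j)}.
\end{equation}
By \eqref{eq:Q1} and \eqref{eq:Q2}, for almost every $(x,\theta)$ and all large $M$,
\[\mu(Q_{j+N,j})\leq M^6\big(2^{-\phi(j+N,j')}+2^{-\psi(N)-\gamma j+\kappa N+m(j'-j)}\big).\]
Taking logarithms gives (c).

(d) Fix $\theta$, and recall that $|\theta-\theta_a|<2^{-a}$. If $i\geq a+j$, then the values of $\pi_{\theta_a}$ on a cell $Q_{i,j}$ differ by less than $2\cdot2^{-a-j}$. So this cell meets at most three cells $\widehat Q_{a,j}$. Apply Lemma~\ref{l:gr} to the common refinement of the two partitions, with $(Q_{i,j}\cap\widehat Q_{a,j})^*=Q_{i,j}$. This gives the second assertion, and for $i=a+j$ it gives $\mu(Q_{a+j,j})\leq M^6\mu(\widehat Q_{a,j})$. Interchanging $\theta$ and $\theta_a$ gives $\mu(\widehat Q_{a,j})\leq M^6\mu(Q_{a+j,j})$.
\end{proof}

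\subsection{The planar estimate}
We need a version of Theorem~\ref{t:RW} for measures. The passage from tubes to projections is standard, see \cite[Section~6]{OS}; we include it in the form that we use.

\begin{lemma}\label{l:RW}
Let $s\in(0,1]$, $t\in(0,2]$ and $0<\lambda<\chi(s,t)$. There is $\eta>0$ such that the following holds for all small enough dyadic $\delta$. Let $\mu'$ and $\nu'$ be Borel measures of mass at most $1$ on $[0,1)^2$ and $[0,1)$, respectively. Assume that
\[\mu'(D)\leq\delta^{-\eta}\rho^t\quad\textrm{and}\quad\nu'(I)\leq\delta^{-\eta}\rho^s\]
for all dyadic squares $D$ and dyadic intervals $I$ of side $\rho\in[\delta,1]$. Let $B\subset[0,1)^2\times[0,1)$ be a Borel set with sections $B_\xi=\{z:(z,\xi)\in B\}$. If each set $\pi_\xi(B_\xi)$ can be covered by at most $\delta^{-\lambda}$ intervals of length $\delta$, then $(\mu'\times\nu')(B)\leq\delta^\eta$.
\end{lemma}

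\begin{proof}
Fix $\lambda'\in(\lambda,\chi(s,t))$, and let $\zeta$ be given by Theorem~\ref{t:RW} for $\lambda'$. Choose $\eta>0$ with $5\eta<\min\{\zeta,\lambda'-\lambda\}$. Suppose that $(\mu'\times\nu')(B)>\delta^\eta$.

The dyadic squares and intervals of side $\delta$ with mass below $\delta^3$ have total mass at most $2\delta$. By pigeonholing the others, we find $p,q>0$, a family $\iP_0$ of dyadic $\delta$-squares with masses in $(p/2,p]$, and a family $\iJ$ of dyadic $\delta$-intervals with masses in $(q/2,q]$, such that
\[(\mu'\times\nu')\Big(B\cap\Big(\bigcup\iP_0\times\bigcup\iJ\Big)\Big)\geq\delta^{2\eta}.\]
Note that $\#\iP_0\leq2/p$ and $\#\iJ\leq2/q$. For $J\in\iJ$ choose $\xi_J\in J$ at which $\mu'(B_\xi\cap\bigcup\iP_0)$ is at least its $\nu'$-average over $J$. Call $(P,J)\in\iP_0\times\iJ$ \emph{good} if $P$ meets $B_{\xi_J}$. There are at least $\delta^{2\eta}/(pq)$ good pairs.

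Let $M=\lceil\delta^{3\eta}/q\rceil$, and let $\iP$ consist of the squares that belong to at least $M$ good pairs. The other squares account for at most $2\delta^{3\eta}/(pq)$ good pairs, so $\#\iP\geq\delta^{3\eta}/p$. A dyadic square of side $\rho\in[\delta,1]$ contains at most
\[2\delta^{-\eta}\rho^t/p\leq2\delta^{-4\eta}\rho^t\#\iP\]
members of $\iP$. Hence $\iP$ is a $(\delta,t,\delta^{-\zeta})$-set.

For each $P\in\iP$ select $M$ good pairs $(P,J)$. For each of them pick $z\in P\cap B_{\xi_J}$, and take the dyadic $\delta$-tube whose square contains $(\xi_J,\pi_{\xi_J}z)$. This gives a family $\iT(P)$ of $M$ tubes meeting $P$, with distinct slope intervals $J$. A dyadic interval of length $\rho\in[\delta,1]$ contains at most $2\delta^{-\eta}\rho^s/q\leq2\delta^{-4\eta}\rho^sM$ members of $\iJ$. So $\iT(P)$ is a $(\delta,s,\delta^{-\zeta})$-set.

Altogether at most $2\delta^{-\lambda}$ tubes were chosen with any given slope interval $J$. Therefore
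\[\#\bigcup_{P\in\iP}\iT(P)\leq4\delta^{-\lambda}/q\leq4\delta^{-\lambda-3\eta}M<\delta^{-\lambda'}M.\]
This contradicts Theorem~\ref{t:RW}.
\end{proof}

\begin{lemma}\label{l:bad}
Let $n=2$, and let $s,t,\lambda,\eta$ be as in Lemma~\ref{l:RW}. For $\mu\times\nu$-a.e.\ $(x,\theta)$, all large integers $R$, and all integers $0\leq a,b\leq R^2$, at least one of the following fails:
\begin{enumerate}[(i)]
\item $\mu(\widehat Q_{a,b+l})\leq2^{\eta R-tl}\mu(\widehat Q_{a,b})$ for all $l=0,\dots,R$;
\item $\nu(D_{a+l}(\theta))\leq2^{\eta R-sl}\nu(D_a(\theta))$ for all $l=0,\dots,R$;
\item $\mu(Q_{a+b+R,b}\cap\widehat Q_{a,b})\geq2^{-\lambda R}\mu(\widehat Q_{a,b})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\iB$ be the set of $(x,\theta)$ satisfying all three conditions for given $a,b,R$, and let $\delta=2^{-R}$. By the Borel--Cantelli lemma it is enough to show that $(\mu\times\nu)(\iB)\leq\delta^\eta$ for large $R$, uniformly in $a$ and $b$.

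Fix a dyadic interval $I$ of length $2^{-a}$ with $\nu(I)>0$, and let $\theta_a$ be its left endpoint. The partitions into cells $\widehat Q_{a,j}$ are the same for all $\theta\in I$. Fix a cell $Q=\widehat Q_{a,b}$ with $\mu(Q)>0$. For suitable integers $k_1,k_2$ the affine map
\[Ax=(2^{a+b}\pi_{\theta_a}x-k_1,\ 2^bx_2-k_2)\]
sends $Q$ onto $[0,1)^2$. It sends the cells $\widehat Q_{a,b+l}\subset Q$ onto the dyadic squares of side $2^{-l}$. The map $\theta\mapsto\xi=2^a(\theta-\theta_a)$ sends $I$ onto $[0,1)$, and
\begin{equation}\label{eq:aff}
\pi_\xi(Ax)=2^{a+b}\pi_\theta x+c(\theta),
\end{equation}
where $c(\theta)$ does not depend on $x$.

On $Q\times I$, condition (i) depends only on $x$ and condition (ii) depends only on $\theta$. Restrict $\mu/\mu(Q)$ to the points of $Q$ satisfying (i), and restrict $\nu/\nu(I)$ to the points of $I$ satisfying (ii). The images $\mu'$ and $\nu'$ of these measures under the above maps satisfy the hypotheses of Lemma~\ref{l:RW}.

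For fixed $\theta\in I$, the points of $Q$ satisfying (iii) lie in at most $\delta^{-\lambda}$ cells $Q_{a+b+R,b}$, because these cells are disjoint. By \eqref{eq:aff}, $\pi_\xi\circ A$ maps each such cell into an interval of length $\delta$. Lemma~\ref{l:RW} now gives
\[(\mu\times\nu)(\iB\cap(Q\times I))\leq\delta^\eta\mu(Q)\nu(I).\]
Summing over $Q$ and $I$ gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:prof}]
Fix $(x,\theta)\in\supp\mu\times\supp\nu$ for which $\phi$ and $\psi$ are finite and Lemma~\ref{l:typ} holds. If $n=2$, assume also that Lemma~\ref{l:bad} holds for all admissible rational triples $(s,t,\lambda)$. Almost every pair has these properties.

Given $N_k\to\infty$, apply Lemma~\ref{l:typ} with $M=N_k^2$. The error terms are then $o(N_k)$. By (a), the rescaled functions in the definition of a profile are locally bounded, and they are Lipschitz on compact sets up to errors tending to zero. The Arzel\`a--Ascoli argument gives a subsequence along which they converge locally uniformly.

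Now let $(\Phi,g)$ be the profile along any sequence $N_k$. Then (P1) follows from (a), and (P2) follows from (b). The cell $Q_{i,i}$ has diameter $\lesssim2^{-i}$, so the Frostman condition gives (P3). Applying (c) with $N=N_k$, $j=\lfloor vN_k\rfloor$ and $j'=\lfloor(v+\eps)N_k\rfloor$ gives (P4).

In (P5) we may assume, by continuity of $\chi$, that $s$ and $t$ are rational. Let $\lambda\in(0,\chi(s,t))$ be rational, and put
\[a=\lfloor uN_k\rfloor,\qquad b=\lfloor vN_k\rfloor,\qquad R=\lfloor rN_k\rfloor.\]
By (d), uniform convergence, and the two steepness assumptions, conditions (i) and (ii) of Lemma~\ref{l:bad} hold for large $k$. Hence (iii) fails for large $k$. Together with both parts of (d), this gives
\[\phi(a+b+R,b)\geq\phi(a+b,b)+\lambda R-o(N_k).\]
Dividing by $N_k$, and letting $k\to\infty$ and then $\lambda\to\chi(s,t)$, we obtain (P5).
\end{proof}

\section{Sets with many exceptional projections}\label{s:ex}

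This section proves Theorems~\ref{t:ex1} and~\ref{t:ex2} using sets defined by digit restrictions. The arithmetic is that of the single-scale construction of Orponen and Ren \cite[Section~3]{OR}, which we arrange along a sparse sequence of scales.

All intervals in this section are intervals of positive integers, except for $[0,1]$. For $S\subset\N^+$ let
\[C(S)=\Big\{\sum_{i\in S}e_i2^{-i}: e_i\in\{0,1\}\Big\}.\]
The Hausdorff and packing dimensions of $C(S_1)\times\dots\times C(S_d)$ are the lower and upper limits of
\[h^{-1}\sum_{l=1}^d\#(S_l\cap[1,h])\quad\textrm{as }h\to\infty.\]
This is standard, and follows by considering the measure under which the free digits are independent and uniform; compare \cite[Chapters~1 and~2]{BP}.

\begin{lemma}\label{l:dig}
Let $R,S,T\subset\N^+$ and $\sigma\geq0$. Suppose that for each large $h$ there are an integer $j=o(h)$ and a set $U\subset[1,h]$ such that
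\begin{enumerate}[(i)]
\item $U$ contains all elements not exceeding $h$ of the sets $R\setminus[1,j]$ and $T+(S\setminus[1,j])$;
\item $U$ is a union of $o(h/\log h)$ disjoint intervals;
\item $\#U\leq(\sigma+o(1))h$.
\end{enumerate}
Then $\overline{\dim}_M(C(R)+\theta C(S))\leq\sigma$ for every $\theta\in C(T)$.
\end{lemma}

\begin{proof}
Let $x\in C(R)$ and $y\in C(S)$. The first $j$ digits of $x$ and $y$ contribute one of at most $4^j$ values to $x+\theta y$. The remaining digits contribute $\sum_ic_i2^{-i}$ with integers $0\leq c_i\leq i$, where $c_i=0$ for $i\in[1,h]\setminus U$. The terms with $i>h$ add up to at most $(h+2)2^{-h}$. The terms in an interval $[p,q]\subset U$ add up to $2^{-q}$ times a non-negative integer smaller than $h2^{q-p+1}$. If $U$ consists of $J$ intervals, it follows that $C(R)+\theta C(S)$ is covered by
\[4^j2^{\#U}h^J(h+2)\leq2^{(\sigma+o(1))h}\]
real intervals of length $2^{-h}$.
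\end{proof}

For $p\in\N^+$ and $c\geq0$ let $W(p,c)=\bigcup_{l\geq0}(lp,(l+c)p]$. Then
\[W(p,c)+W(p,c')\subset W(p,c+c').\]
Put
\[p_k=2^{4^k},\qquad A_k=p_k^2,\qquad B_k=p_k^3,\qquad\eps_k=B_{k-1}/p_k.\]
Thus $p_{k+1}=p_k^4$, the numbers $\eps_k$ decrease to $0$, and $[1,B_{k-1}]\subset W(p_k,\eps_k)$.

In both constructions, given a large $h$, we define $k$ by $kA_k<h\leq(k+1)A_{k+1}$ and take $j=A_k$. Then $j=o(h)$ and $\log h=O(\log p_k)$. Our sets $U$ will consist of $O(h/p_k)$ intervals, so they will satisfy condition (ii) of Lemma~\ref{l:dig}.

\begin{proof}[Proof of Theorem~\ref{t:ex1}]
Let $\alpha=\sigma/m$ and $\beta=\gamma-\sigma$, so that $0<\beta\leq\alpha<1$. Define
\begin{align*}
R&=\bigcup_k\big(W(p_k,\alpha)\cap(A_k,A_{k+1}]\big),\\
S&=\bigcup_k\big(W(p_k,\beta)\cap(A_k,A_{k+1}]\big),\\
T&=\bigcup_k\big(W(p_k,\alpha-\beta)\cap(kA_k,B_k]\big).
\end{align*}
The sets $R$ and $S$ have densities $\alpha$ and $\beta$, and $T$ has upper density at least $\alpha-\beta$.

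For $h,k,j$ as above, $T\cap[1,h]$ is contained in each of the sets $[1,B_k]$, $W(p_k,\alpha-\beta+\eps_k)$ and $W(p_{k+1},\eps_k)$. Hence condition (i) of Lemma~\ref{l:dig} holds if $U$ is the intersection of $[1,h]$ with
\[\big(W(p_k,\alpha+\eps_k)\cap[1,A_{k+1}+B_k]\big)\cup\big(W(p_{k+1},\alpha+\eps_k)\setminus[1,A_{k+1}]\big).\]
Since $p_k=o(A_k)$ and $B_k=o(A_{k+1})$, we have $\#U\leq(\alpha+o(1))h$. Therefore
\[\overline{\dim}_M(C(R)+\theta C(S))\leq\alpha\quad\textrm{for all }\theta\in C(T).\]

Let $K=C(R)^m\times C(S)\times\{0\}^{n-m-1}$. Then $\dim K=m\alpha+\beta=\gamma$. Consider the matrices $\theta\in\M$ whose first column lies in $-C(T)^m$ and whose other $\kappa$ entries lie in $[0,1]$. For each of them $\pi_\theta(K)$ is contained in a product of $m$ sets of upper Minkowski dimension at most $\alpha$, so $\Dim\pi_\theta(K)\leq\sigma$. These matrices form a set of packing dimension at least
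\[\kappa+m(\alpha-\beta)=\kappa+\sigma-m(\gamma-\sigma).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ex2}]
Let $\beta=\gamma/2$, and let $L$ be a power of $2$ with $L\geq2/(1-\beta)$; thus $L\geq4$. Put $C=L^2$ and $a=L^2(1-\sigma)\in(0,1)$. Taking the unions over all sufficiently large $k$, define
\begin{align*}
S&=\bigcup_k\Big(\big(W(p_k,\beta)\cap(A_k,LB_k]\big)\cup\big(W(LB_k,\beta)\cap(LB_k,A_{k+1}]\big)\Big),\\
T&=\bigcup_k(aB_k,B_k].
\end{align*}
Each of the ranges $(A_k,LB_k]$ and $(LB_k,A_{k+1}]$ consists of whole periods of the corresponding set $W$, and each period starts with its block of elements. Hence $S$ has lower density $\beta$, and $K=C(S)^2$ satisfies $\dim K=\gamma$. Also $\Dim C(T)\geq1-a$.

For $h,k,j$ as above we have $T\cap[1,h]\subset[1,B_{k-1}]\cup(aB_k,B_k]$. Note that $[1,B_k]\subset W(LB_k,1/L)$ and $\beta+1/L\leq1-1/L$. It follows that condition (i) of Lemma~\ref{l:dig} holds with $R=S$ if $U$ is the intersection of $[1,h]$ with the union of the four sets
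\begin{gather*}
W(p_k,\beta+\eps_k)\cap[1,aB_k],\qquad(aB_k,LB_k],\\
W(LB_k,1-1/L)\cap(LB_k,A_{k+1}],\qquad W(p_{k+1},\beta+\eps_k)\setminus[1,A_{k+1}].
\end{gather*}

We count the elements of $[1,h]\setminus U$. If $h\leq2LB_k$, their number is at least
\[(1-\beta)\min\{h,aB_k\}-o(h)\geq ah/L^2-o(h).\]
If $2LB_k<h\leq A_{k+1}$, their number is at least
\[(\lfloor h/(LB_k)\rfloor-1)B_k\geq h/(3L).\]
If $h>A_{k+1}$, their number is at least
\[A_{k+1}/(3L)+(1-\beta)(h-A_{k+1})-o(h)\geq h/(3L)-o(h).\]
As $1/(3L)\geq a/L^2=1-\sigma$, in all cases $\#U\leq(\sigma+o(1))h$. By Lemma~\ref{l:dig}, $\Dim\pi_\theta(K)\leq\sigma$ for every $\theta\in-C(T)$. Hence
\[\Dim E_1(K,\sigma)\geq1-a=1-C(1-\sigma).\qedhere\]
\end{proof}

\end{document}
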